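# Hölder continuity of the density in first-order mean field games and in congested transport

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the density and the flux of a first-order mean field game with power-type local coupling are locally Hölder continuous, including across the boundary of the vacuum. This holds in every dimension, for every power, and with Hölder continuous coefficients. It covers stationary games, time-dependent games, and planning problems with arbitrary endpoint measures of finite action. We also prove that the optimal flow of congested transport is locally Hölder continuous, which answers an open question on widely degenerate elliptic equations.

## 1. Introduction

We study the system

$$u_t+H(z,Du)=f(z,m),\qquad m_t+\operatorname{div}\big(mD_pH(z,Du)\big)=0,\qquad z=(t,x)\in\mathbb R^{1+d},\tag{1.1}$$

and its stationary version. The usual form of (1.1) is obtained by reversing time. The model case is $H=|p|^2/2+V(z)$, $f=m^\theta$ with $\theta>0$. As P.-L. Lions observed, eliminating $m$ gives an elliptic equation for $u$ in space-time. This equation degenerates where $m=0$.

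### Previous results

*Without vacuum.* Solutions are smooth when $f(0^+)=-\infty$ and the data are smooth and positive (Lions, Muñoz [15], Porretta [17]). Gomes and Patrizi [11] treat stationary games with switching. For power couplings they require $\theta<2/d$, together with further conditions on $\theta$ and $H$, and they exclude vacuum.

*With vacuum, in any dimension.* Weak solutions exist [4, 5, 13]. Under additional hypotheses, the density has Sobolev regularity [12] and is bounded [14, 17]. In the stationary case $u$ is Hölder continuous [1]. Cardaliaguet, Muñoz and Porretta [6] write that "even basic matters of regularity such as the continuity of the density, have largely remained open issues".

*With vacuum, for $d=1$.* Continuity of $m$ is proved in [6], as is Hölder continuity for nondegenerate bump-shaped data. Muñoz [16] obtained the optimal regularity for such data. The Hölder and sharp estimates use one-dimensional Lagrangian coordinates.

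*Congested transport.* The optimal flow in the model of Brasco, Carlier and Santambrogio [3] satisfies

$$\operatorname{div}\sigma=S,\qquad \sigma=(|Du|-1)_+^{q}\frac{Du}{|Du|},\qquad q>0.\tag{1.2}$$

Continuity of $\sigma$ is due to Santambrogio and Vespri [19] for $d=2$ and to Colombo and Figalli [7] in general; see also [2, 21]. Whether it is Hölder continuous is recorded as an open question in [21, Remark 3.8].

### New results

Fix $\theta>0$, $\Lambda\ge1$, $\beta\in(0,1]$ and $M>0$. We assume the following.

* **(H1)** $H(z,\cdot)\in C^2$, $\ \Lambda^{-1}I\le D_p^2H\le\Lambda I$, and $|H(z,0)|+|D_pH(z,0)|\le\Lambda$.
* **(H2)** $f(z,\cdot)\in C[0,\infty)\cap C^1(0,\infty)$, $\ f(z,0)=0$, and $\Lambda^{-1}m^{\theta-1}\le f_m\le\Lambda m^{\theta-1}$.
* **(H3)** $|H(z,p)-H(z',p)|\le M|z-z'|^\beta(1+|p|^2)$ and $|f(z,m)-f(z',m)|\le M|z-z'|^\beta(1+m^\theta)$.

A nonzero $f(z,0)$ can be absorbed into $H$. Put $n=d+1$, $q=1/\theta$ and $P=1+q$. We write $\nabla=(\partial_t,D)$, and $\operatorname{Div}$ for the space-time divergence. Let $L(z,v)=\sup_p\,(p\cdot v-H(z,p))$, and set

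$$b=D_pH(z,Du),\quad J=m(1,b),\quad e=m\big(L(z,b)+f(z,m)\big),\quad E=m^{1+\theta}+m|b|^2 .$$

**Definition.** A *weak solution* of (1.1) in an open set $\Omega$ is a pair with $u\in L^\infty_{loc}$, $Du\in L^2_{loc}$, $m\ge0$ and $E\in L^1_{loc}$, such that in distributions

$$u_t+H(z,Du)\le f(z,m),\qquad \operatorname{Div}J=0,\qquad \operatorname{Div}(uJ)=e.\tag{1.3}$$

The last relation is the local form of the usual energy identity. For Lipschitz $u$ it says that the first relation is an equality a.e. on $\{m>0\}$.

**Theorem 1.** *There is $\alpha=\alpha(d,\theta,\Lambda,\beta)>0$ such that every weak solution satisfies*
$$m,\ \ mD_pH(z,Du)\in C^\alpha_{loc}(\Omega).$$
*On the open set $\{m>0\}$, $u$ is $C^1$ and the Hamilton–Jacobi equation holds pointwise. If $H$ and $f$ are smooth (for $m>0$), then $u$ and $m$ are smooth there.*

For the standard variational problems no assumption on $u$ is needed. Let $F(z,m)=\int_0^mf(z,s)\,ds$.

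**Theorem 2.** *Let $\Omega=(0,T)\times\mathbb T^d$, and let $m_0,m_T$ be probability measures. Suppose that $J=m(1,b)\in L^1$ minimizes, with finite value,*
$$\mathcal B(J)=\int_\Omega mL(z,b)+F(z,m)$$
*subject to $m\ge0$, $\operatorname{Div}J=0$, $m(0)=m_0$, $m(T)=m_T$. Then $J$ is the flux of a weak solution. In particular $m,\,mb\in C^\alpha_{loc}(\Omega)$.*

The weak solutions of [4, 5] minimize $\mathcal B$ plus a terminal cost. They therefore minimize $\mathcal B$ for their own endpoints, so Theorem 2 applies to them under (H1)–(H3).

**Theorem 3.** *Let $H,f$ be independent of $t$, let $\lambda\in\mathbb R$, and let $S_0\in L^\nu_{loc}$ with $d<\nu<\infty$. Suppose that $u\in W^{1,2P}_{loc}$ and $m\ge0$ satisfy, in an open subset of $\mathbb R^d$,*
$$f(x,m)=\big(H(x,Du)+\lambda u\big)_+,\qquad-\operatorname{div}\big(mD_pH(x,Du)\big)+\lambda m=S_0 .$$
*Then $u$ is locally Lipschitz, and $m,\ mD_pH(x,Du)\in C^\alpha_{loc}$ with $\alpha=\alpha(d,\theta,\Lambda,\beta,\nu)>0$.*

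With $\lambda=S_0=1$, this is the system satisfied by each mode of [11] away from the switching set. We do not treat the switching set itself.

**Theorem 4.** *Let $d\ge2$, $q>0$, and $S\in L^\nu_{loc}$ with $d<\nu<\infty$. If $u\in W^{1,1+q}_{loc}$ solves (1.2), then $\sigma$ and $(|Du|-1)_+Du/|Du|$ belong to $C^\alpha_{loc}$, with $\alpha=\alpha(d,q,\nu)>0$.*

Our exponents are not claimed to be sharp. Hölder continuity is the right class, however: the self-similar densities of [6] vanish like $\operatorname{dist}^{1/\theta}$.

### Method and conventions

We attach to each point a cylinder that follows the velocity at that point and has aspect ratio $\sqrt{f(m)}$. Galilean invariance makes the estimates in these cylinders universal. The main new step shows that the cylinder of a point cannot be crossed at high relative speed by the much larger cylinder of a denser point. It follows that the solution is regular on a scale that is a *power* of $m$.

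Truncated directional derivatives are used as subsolutions as in [7, 19]. The integration by parts in Lemma 2.2(c) follows DiBenedetto's treatment of the $p$-Laplacian [8]. Intrinsic scaling was used for $d=1$ in [6].

Constants are *universal* if they depend only on $d,\theta,\Lambda$. The constants $c,C$ are universal unless stated otherwise. Balls in $\mathbb R^n$ are denoted $B_r$, and balls in $\mathbb R^d$ are denoted $B_r'$. The hypotheses give

$$e\ge cE-C,\qquad f(z,m)^P\le CE,\qquad |J|\le C\big(1+E^{1-1/(2P)}\big).\tag{1.4}$$

We use the following classical results.

* **(T1)** [9, Ch. 8] Let $\mathsf A$ be measurable and uniformly elliptic. Bounded solutions of $\operatorname{Div}(\mathsf A\nabla v)=0$ satisfy interior Hölder estimates. If $v>0$ is a supersolution in a connected open set $U$ and $U'\Subset U$, then $\int_{U'}v\le C\inf_{U'}v$ and $\int_{U'}|\nabla\log v|^2\le C$. Here $C$ depends on $U,U'$ and the ellipticity.
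* **(T2)** [10, Ch. 1], [9] Let $\mathcal F$ be smooth with positive definite Hessian, and let $\psi\in C^2(\overline B_1)$. Then $\int_{B_1}\mathcal F(\nabla v)$ has a minimizer among Lipschitz functions equal to $\psi$ on $\partial B_1$. It is smooth in $B_1$, it satisfies $|v|\le\max|\psi|$, and its Lipschitz constant is bounded in terms of $\psi$ alone.
* **(T3)** [20] Let $k>1$, and let $u\in W^{1,k}_{loc}$ solve $\operatorname{div}\mathcal A=\mathcal S$ in a domain of $\mathbb R^d$. Assume that $\mathcal A\cdot Du\ge c|Du|^k-C(1+|u|)^k$. Assume also that $|\mathcal A|$ and $|\mathcal S|-|S_0|$ are at most $C(1+|u|+|Du|)^{k-1}$, where $S_0\in L^\nu$, $\nu>d$. Then $u$ is locally Hölder continuous, with estimates depending only on these data and on $\sup|u|$.

We also use Campanato's criterion, and the fact that $X_{j+1}\le C^{j+1}X_j^{1+\gamma}$ with $\gamma>0$ forces $X_j\to0$ when $X_0$ is small.

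## 2. The main estimate

In this section $H=H(p)$ is smooth and satisfies (H1). Let $0<\varepsilon<1$. Let $\phi:\mathbb R\to(0,\infty)$ be smooth, with $\phi'>0$ and

$$\Lambda^{-1}s^q\le\phi(s)\le\Lambda s^q,\qquad\Lambda^{-1}s^q\le s\phi'(s)\le\Lambda s^q\qquad\text{for }s\ge\varepsilon/2.\tag{2.1}$$

Let $u\in C^\infty(B_1)$ satisfy $|u|\le\Lambda$, $|\nabla u|\le N$, and

$$\operatorname{Div}J=0,\qquad\text{where}\quad h=u_t+H(Du),\quad b=DH(Du),\quad J=\phi(h)(1,b).$$

**Proposition 2.1.** *There are universal $C,\alpha_1>0$, independent of $N$, such that if $\varepsilon\le\varepsilon_0(N)$, then in $B_{1/2}$*
$$\phi(h)(1+|b|^2)\le C,\qquad|J(z)-J(z')|\le C|z-z'|^{\alpha_1}+C\varepsilon^{q/2}.$$

Differentiation gives $\partial_iJ=\mathsf A\nabla\partial_iu$, where $\mathsf A$ is the symmetric matrix with

$$\mathsf A\xi\cdot\xi=\phi'(h)(\xi_0+b\cdot\xi')^2+\phi(h)\,D^2H(Du)\xi'\cdot\xi',\qquad\xi=(\xi_0,\xi').\tag{2.2}$$

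So every directional derivative of $u$ solves $\operatorname{Div}(\mathsf A\nabla\,\cdot)=0$.

Let $z_0=(t_0,x_0)$ satisfy $\omega:=h(z_0)\ge\varepsilon$, and put $p_0=Du(z_0)$, $b_0=b(z_0)$. Define

$$Q_\tau(z_0)=\{(t_0+s,\ x_0+sb_0+y):\ |s|\le\tau,\ |y|\le\tau\sqrt\omega\},\qquad w=u_t+b_0\cdot Du-L(b_0).$$

Then $w(z_0)=\omega$, and

$$h-w=H(Du)-H(p_0)-b_0\cdot(Du-p_0)\ge\frac{|Du-p_0|^2}{2\Lambda}.\tag{2.3}$$

**Lemma 2.2.** *There are universal $\eta\in(0,1/8)$ and $\alpha_0>0$ with the following property. Suppose that $Q=Q_\tau(z_0)\subset B_1$ and $h\le(1+\eta)\omega$ on $Q\cap\{w>0\}$. Then:*

*(a) $w>\omega/2$ on some segment $\{(t_0+s,\,x_0+sb_0+y):|s|\le3\tau/4\}\subset Q$.*

*(b) Every time slice of $Q$, including the top and the bottom, contains a point where $w\ge\omega/2$.*

*(c) If $h\le(1+\eta)\omega$ on all of $Q$, then for $0<\rho\le1/4$,*
$$\frac{|h-\omega|}{\omega}+\frac{|Du-p_0|}{\sqrt\omega}\le C\rho^{\alpha_0}\quad\text{on }Q_{\rho\tau}(z_0).$$

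*Proof.* Replace $u$, $H$ and $\phi$ by

$$\frac{u(t_0+\tau t,\ x_0+\tau tb_0+\tau\sqrt\omega\,x)-\tau tL(b_0)-\tau\sqrt\omega\,p_0\cdot x}{\tau\omega},$$

$$\frac{H(p_0+\sqrt\omega\,p)-H(p_0)-\sqrt\omega\,b_0\cdot p}{\omega},\qquad\frac{\phi(\omega s)}{\omega^q}.$$

The equation and the bounds on $D^2H$ are preserved. The new $h$, $u_t$ and $Du$ are the old $h/\omega$, $w/\omega$ and $(Du-p_0)/\sqrt\omega$. Write $Q_r=[-r,r]\times\overline{B_r'}$. We may thus assume that

$$Q=Q_1,\quad H(0)=0,\quad DH(0)=0,\quad w=u_t,\quad\nabla u(0)=(1,0),$$

and that (2.1) holds for $s\ge1/2$.

On $\{w\ge1/2\}$ we have $1/2\le h\le2$ and $|Du|\le C$. On this set, therefore, $|J|\le C$ and $\mathsf A$ is uniformly elliptic. Let $\tilde{\mathsf A}=\mathsf A$ on $\{w>1/2\}$ and $\tilde{\mathsf A}=I$ elsewhere. Put

$$v=1+2\eta-\max(w,\tfrac12).$$

Then $\eta\le v\le1$ and $v(0)=2\eta$. Moreover $v$ is a supersolution for $\tilde{\mathsf A}$. To see this, test the equation for $w$ with $\zeta\chi(w)$, where $\zeta\ge0$ and the nondecreasing functions $\chi$ increase to $1_{(1/2,\infty)}$. By (T1),

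$$\int_{Q_{3/4}}v\le C\eta,\qquad\int_{Q_{3/4}}|\nabla v|\le\|v\|_{L^2(Q_{3/4})}\|\nabla\log v\|_{L^2(Q_{3/4})}\le C\sqrt\eta.\tag{2.4}$$

(a) By Fubini there is $y\in B'_{3/4}$ with $\int_{-3/4}^{3/4}(v+|v_t|)(t,y)\,dt\le C\sqrt\eta$. For small $\eta$ this gives $v<1/2$, and hence $w>1/2$, on the whole segment.

(b) Suppose that $w<1/2$ on the slice $\{t=t_1\}$. Then $t_1\neq0$. We treat $t_1>0$; the other case is symmetric. Near the slice, $v=\frac12+2\eta$. For $t\ge t_1$, redefine $v$ to be this constant and $\tilde{\mathsf A}$ to be $I$. This gives a positive supersolution in $(-1,3)\times B_1'$. By (T1), $\frac12|B'_{1/2}|\le Cv(0)=2C\eta$, which is false for small $\eta$.

(c) We have no universal pointwise bound for $J$ on $\{w<1/2\}$. We first bound it along lines.

Along a path with velocity $\dot\gamma$ we have $\frac d{dt}u\le h+L(\dot\gamma)$, and $h\le2$. Let $y$ be as in (a), and let $|x|\le1/2$. Then

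$$u(-\tfrac12,x)\le u(-\tfrac34,y)+C\le u(\tfrac34,y)+C\le u(\tfrac12,x)+2C.$$

Integrating $H(Du)=h-u_t$ in time gives

$$\int_{-1/2}^{1/2}(1+|J|)^2(t,x)\,dt\le C\int_{-1/2}^{1/2}(1+|Du|^2)(t,x)\,dt\le C.\tag{2.5}$$

Let $d\mu=(1+|J|)\,dz$ and $s=2+1/n$. For $g\in C^1$ supported in $Q_{1/2}$, (2.5) and Sobolev's inequality give

$$\int|g|^s\,d\mu\le C\int\max_t|g|^s\,dx\le C\int|g|^{s-1}|g_t|\,dz\le C\|\nabla g\|_{L^2}^s.\tag{2.6}$$

Set $k_j=\frac12+2^{-j-2}$, $r_j=\frac14+2^{-j-2}$ and $A_j=\{w<k_j\}\cap Q_{r_j}$. Let $\zeta$ be a smooth cutoff between $Q_{r_{j+1}}$ and $Q_{r_j}$. Let $T$ be smooth and nonincreasing, equal to $1$ below $k_{j+1}$ and to $0$ above $k_j$, with $|T'|\le C2^j$.

Test $\operatorname{Div}\partial_tJ=0$ with $\zeta^2T(w)$, and integrate by parts in $t$:

$$\begin{aligned}\int\zeta^2|T'(w)|\,\mathsf A\nabla w\cdot\nabla w&=\int T(w)\,\partial_tJ\cdot\nabla(\zeta^2)\\&=-\int T(w)\,J\cdot\nabla\partial_t(\zeta^2)-\int T'(w)\,w_t\,J\cdot\nabla(\zeta^2).\end{aligned}$$

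The first term in the last line is at most $C4^j\mu(A_j)$. Where $T'(w)\ne0$, $J$ is bounded and $\mathsf A$ is uniformly elliptic. Young's inequality therefore gives $\int\zeta^2|T'(w)||\nabla w|^2\le C8^j\mu(A_j)$. Hence $\|\nabla(\zeta T(w))\|_{L^2}^2\le C16^j\mu(A_j)$, and (2.6) yields

$$\mu(A_{j+1})\le C\big(16^j\mu(A_j)\big)^{s/2}.$$

By (2.4), $|A_0|\le C\eta$. By (2.5), it follows that $\mu(A_0)\le C\sqrt\eta$. For small $\eta$ we conclude that $\mu(A_j)\to0$, so $w\ge1/2$ on $Q_{1/4}$. There $\nabla u$ is bounded and $\mathsf A$ is uniformly elliptic. Now (c) follows from (T1) applied to the derivatives of $u$. ∎

*Proof of Proposition 2.1.*

**Step 1: an upper bound.** Let $\ell(z)=\frac78-|z|$ and $W=1+Ah_++|Du|^2$, where $A\ge1$ is a universal constant fixed below. Let $z_0$ maximize

$$G=\ell^{\,4+2\theta}\,h_+\,W^{1+\theta}\quad\text{on }\overline B_{7/8}.$$

We claim that $G(z_0)\le C$. If $h(z_0)<\varepsilon$, then $G(z_0)\le\varepsilon(1+A+N^2)^{1+\theta}\le1$, by the choice of $\varepsilon_0(N)$. So assume that $\omega=h(z_0)\ge\varepsilon$ and $\ell(z_0)>0$.

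Put $\tau=c_0\,\ell(z_0)/\sqrt{W(z_0)}$. Then $Q_\tau(z_0)$ lies within distance $Cc_0\ell(z_0)$ of $z_0$. Consider a point of this cylinder where $w>0$ and $h>\omega$. By (2.3), $|Du-p_0|^2\le2\Lambda h\le2\Lambda W/A$. Hence

$$\sqrt{W(z_0)}\le\sqrt{1+Ah+|p_0|^2}\le\big(1+\sqrt{2\Lambda/A}\big)\sqrt W.$$

The maximality of $G(z_0)$ now gives

$$h\le(1-Cc_0)^{-4-2\theta}\big(1+\sqrt{2\Lambda/A}\big)^{2+2\theta}\omega\le(1+\eta)\omega,$$

once $A$ is large and $c_0$ is small. So Lemma 2.2(a) applies. Along its segment, $u$ grows at a rate at least $L(b_0)+\omega/2\ge cW(z_0)-C$. Since $|u|\le\Lambda$, we obtain $\tau W(z_0)\le C$, that is, $\ell(z_0)^2W(z_0)\le C$. Therefore $G(z_0)\le(\ell^2W)^{2+\theta}(z_0)\le C$.

Put $\bar h=\max(h,\varepsilon)$. We have shown that $\bar h\,(1+|Du|^2)^{1+\theta}\le C$ in $B_{3/4}$. Since $1/(1+\theta)\le\min(1,q)$, it follows that in $B_{3/4}$

$$\bar h\le h^*,\qquad1+|b|\le C\bar h^{-1/2},\qquad\bar h^q(1+|b|^2)\le C,\qquad|J|\le C\bar h^{q/2},\tag{2.7}$$

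with $h^*$ universal. As $\phi(h)\le\Lambda\bar h^q$, this proves the first assertion.

**Step 2: the regularity scale is a power of $h$.** Let $K\ge1$. For $z\in B_{3/4}$ with $h(z)\ge\varepsilon$, define

$$\tau(z)=c_1\big(\tfrac34-|z|\big)\big(h(z)/h^*\big)^K.$$

By (2.7), we can fix $c_1$, independently of $K$, so that $Q_{\tau(z)}(z)$ lies within distance $\frac12(\frac34-|z|)$ of $z$. We claim that for a large universal $K$,

$$h\le(1+\eta)h(z)\quad\text{on }Q_{\tau(z)}(z),\quad\text{for every such }z.\tag{2.8}$$

Suppose not, and call $z$ *bad* if (2.8) fails at $z$. Since $h$ is bounded, we can choose a bad $z$ such that, with $\omega=h(z)$, every bad point has $h<(1+\eta)\omega$.

Let $\tau\in(0,\tau(z))$ be the smallest number with $\max_{Q_\tau(z)}h=(1+\eta)\omega$, and let the maximum be attained at $z'$. Then $z'$ is not bad, so Lemma 2.2(c) applies in $Q_{\tau(z')}(z')$. Moreover,

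$$\tau(z')\ge\tfrac12(1+\eta)^K\tau.\tag{2.9}$$

Apply Lemma 2.2(b) and (2.3) in $Q_\tau(z)$. The time slice through $z'$ contains a point $z''$ with

$$|Du(z'')-Du(z)|\le C\sqrt\omega.$$

This slice lies in $Q_{2\tau}(z')$, which is contained in $Q_{\tau(z')/4}(z')$ for large $K$. So Lemma 2.2(c) at $z'$ gives $|Du(z'')-Du(z')|\le C\sqrt\omega$.

Hence $|b(z)-b(z')|\le C\sqrt\omega$. Since $z'\in Q_\tau(z)$, this implies $z\in Q_{C_1\tau}(z')$, with $C_1$ independent of $K$. Apply Lemma 2.2(c) at $z'$ once more. By (2.9), for large $K$,

$$\frac\eta{1+\eta}=\frac{|h(z)-h(z')|}{h(z')}\le C\big(2C_1(1+\eta)^{-K}\big)^{\alpha_0}.$$

This is false for large $K$, and (2.8) is proved.

**Step 3: conclusion.** Let $z,z'\in B_{1/2}$, with $r=|z-z'|$ and $\omega=h(z)\ge h(z')$. Since $J$ is bounded, we may assume that $r$ is smaller than a universal constant.

If $\omega\le\max(\varepsilon,r^{1/(2K+2)})$, the last bound in (2.7) gives the result. Otherwise $\tau(z)\ge c\,\omega^K$, and (2.7) shows that $z'\in Q_{\rho\tau(z)}(z)$ with $\rho=Cr\omega^{-K-1}\le C\sqrt r$. By (2.8) and Lemma 2.2(c),

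$$|h(z')-\omega|\le C\omega r^{\alpha_0/2}\le\omega/2,\qquad|b(z')-b(z)|\le Cr^{\alpha_0/2}.$$

Together with (2.1) and (2.7), this gives $|J(z)-J(z')|\le Cr^{\alpha_0/2}$. ∎

## 3. Two properties of weak solutions

We first explain how to freeze the coefficients. Suppose that $|H(z,p)-H(z_0,p)|\le\delta(1+|p|^2)$ on a ball, where $\delta\le1/(8\Lambda)$. Uniform convexity gives

$$H\big(z_0,(1-4\Lambda\delta)p\big)\le(1-4\Lambda\delta)H(z,p)+C_*\delta,\qquad C_*=1+4\Lambda^2.$$

Therefore, on that ball,

$$u^\delta:=(1-4\Lambda\delta)u-C_*\delta t\quad\text{satisfies}\quad u^\delta_t+H(z_0,Du^\delta)\le f(z,m).\tag{3.1}$$

By Jensen's inequality, mollifications of $u^\delta$ satisfy (3.1) with the right side mollified.

**Lemma 3.1.** *Let $(u,m)$ be a weak solution. Locally there are smooth, uniformly bounded functions $u_k\to u$ a.e., and functions $f_k\to f(z,m)$ in $L^P$, such that*
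$$Du_k\to Du\ \text{ in }L^2,\qquad\partial_tu_k+H(z,Du_k)\le f_k,\qquad J\cdot\nabla u_k\to e\ \text{ in }L^1.$$
*Consequently, if $\Psi\in C^1$ and $\chi\in C^1(\mathbb R)$ with $\chi,\chi'$ bounded, then*
$$\operatorname{Div}\big(\chi(u-\Psi)J\big)=\chi'(u-\Psi)\,(e-J\cdot\nabla\Psi).\tag{3.2}$$
*If also $\chi'\ge0$, then*
$$\partial_t\chi(u)+|D\chi(u)|\le\chi'(u)\big(f(z,m)+C\big).\tag{3.3}$$

*Proof.* Let $\delta_k=Mk^{-\beta}$. Let $u_k$ and $f_k$ be the mollifications at scale $1/k$ of $u^{\delta_k}$ and $f(z,m)$. The Hamilton–Jacobi inequality at each point $z_0$ follows from (3.1) on $B_{1/k}(z_0)$.

Thus $m(L(z,b)+f_k)-J\cdot\nabla u_k\ge0$. The first term tends to $e$ in $L^1_{loc}$. Also $J\cdot\nabla u_k=\operatorname{Div}(u_kJ)\to e$ in distributions. Nonnegative functions that tend to zero in distributions tend to zero in $L^1_{loc}$, so $J\cdot\nabla u_k\to e$ in $L^1_{loc}$.

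Finally, (3.2) and (3.3) follow from the chain rule for $u_k$ and the bound $H\ge|p|-C$. ∎

The reflection

$$(u,J)(z)\mapsto\big(-u(-z),\,J(-z)\big),\tag{3.4}$$

with the coefficients evaluated at $-z$, preserves (1.3), (3.2) and (3.3).

**Lemma 3.2.** *Suppose that $E\in L^1(U)$, $Du\in L^2(U)$, and that (3.2) with $\Psi=0$ and (3.3) hold in $U$. Let $a\in\mathbb R$, and assume one of the following:*

*(i) $U'\Subset U$ are balls, $|u|\le1$ and $|a|\le2$;*

*(ii) $U=I\times\mathbb T^d$ and $U'=I'\times\mathbb T^d$ with intervals $I'\Subset I$, and $u\in L^P(U)$.*

*For each $\ell>0$ there is $\varepsilon_1=\varepsilon_1(\ell,U,U',d,\theta,\Lambda)>0$ such that $\int_U(u-a)_+^P\le\varepsilon_1$ implies $u\le a+\ell$ a.e. in $U'$. The same holds for $-u$.*

*Proof.* Let $v=(u-a')_+$ with $a'\ge a$. Let $0\le\zeta\le1$ be a cutoff in $U$, depending only on $t$ in case (ii). Put

$$\Gamma=1+\|\nabla\zeta\|_\infty,\qquad Y=\int_{\{\zeta>0,\ v>0\}}(1+v^P).$$

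Approximating $(\cdot-a')_+$ in (3.2) gives $\int_{\{v>0\}}\zeta^{2P}e=-\int vJ\cdot\nabla(\zeta^{2P})$. In case (i), $v\le3$ and we bound $J$ by (1.4). In case (ii), only the component $m\le E^{1-1/P}$ of $J$ appears. In both cases Young's inequality gives

$$\int_{\{v>0\}}\zeta^{2P}E\le C\Gamma^{2P}Y.$$

Next let $g=v^P$. Monotone approximation in (3.3), Young's inequality and (1.4) give

$$\partial_tg+|Dg|\le\xi:=C(1+v^P+E)1_{\{v>0\}}.$$

So $\xi-\partial_tg$ is a nonnegative measure, and $|\nabla g|\le\xi+2(\xi-\partial_tg)$. Integrating against $\zeta^{2P}$ shows that $\zeta^{2P}g$ has $BV$ norm at most $C\Gamma^{2P}Y$. The Sobolev and Hölder inequalities then yield

$$\int\zeta^{2P}v^P\le C\Gamma^{2P}Y^{1+1/n}.$$

Take $a_j=a+\ell(1-2^{-j})$, and domains $U_j$ shrinking geometrically from $U$ to $U'$. Set $X_j=\int_{U_j}(u-a_j)_+^P$. The last estimate with $a'=a_{j+1}$, together with Chebyshev's inequality, gives $X_{j+1}\le C^{j+1}X_j^{1+1/n}$, where $C$ now also depends on $\ell,U,U'$. This proves the claim for $u$. For $-u$, use (3.4). ∎

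## 4. Comparison with constant coefficients

To include Theorem 3, we allow a source $S\in L^1$. The last two relations in (1.3) then become

$$\operatorname{Div}J=S,\qquad\operatorname{Div}(uJ)=e+uS.\tag{4.1}$$

Let $0<\delta\le1/(8\Lambda)$. A **$\delta$-solution** is such a solution in $B_4$, with $|u|\le1$ and with $M\le\delta/4$ in (H3), of one of two types.

* **(A)** $S=0$.
* **(B)** Everything is independent of $t$, $\ u\in W^{1,2P}$, $\ f(x,m)=H(x,Du)_+$, and $|S|\le|S_0|+\delta m$ with $\|S_0\|_{L^\nu(B_4')}\le\delta$.

Write

$$\mathcal O(z,r)=\inf_{\xi\in\mathbb R^n}\frac1{|B_r|}\int_{B_r(z)}|J-\xi|.$$

**Lemma 4.1.** *Let $\gamma=1/(4+2\theta)$. Every $\delta$-solution satisfies, for $0<r\le1/2$,*
$$\int_{B_3}E\le C,\qquad\int_{B_{1/2}}(m-C)_+\le C\delta^\gamma,\qquad\mathcal O(0,r)\le Cr^{\alpha_1}+Cr^{-n}\delta^\gamma.$$

*Proof.* Test the second identity in (4.1) with $\zeta^{2P}$, where $\zeta$ is a cutoff between $B_3$ and $B_4$. By (1.4) and Young's inequality, $\int_{B_3}E\le C$. Hence $\int_{B_3}|S|\le C\delta$.

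**The duality gap.** A subscript $0$ denotes data frozen at $z=0$. Let $\phi_0$ be the inverse of $f_0$, extended by zero to $(-\infty,0]$, and let $\Phi_0(s)=\int_0^s\phi_0$. For $\xi=(\xi_0,p)$ put $h=\xi_0+H_0(p)$, and define

$$\begin{aligned}G(\xi)&=\Phi_0(h)+F_0(m)+mL_0(b)-J\cdot\xi\\&=\big[\Phi_0(h)+F_0(m)-mh\big]+m\big[H_0(p)+L_0(b)-b\cdot p\big].\end{aligned}$$

Let $\bar m=\phi_0(h)$ and $\bar b=DH_0(p)$. The first bracket is at least $F_0(m)-F_0(\bar m)-f_0(\bar m)(m-\bar m)$. So (H1) and (H2) give

$$G(\xi)\ge c\,(m+\bar m)^{\theta-1}|m-\bar m|^2+c\,m|b-\bar b|^2.\tag{4.2}$$

Let $\psi_k$ be mollifications of the function $u^\delta$ in (3.1), at scales tending to zero. Let $\zeta$ be a cutoff between $B_1$ and $B_2$. By (4.1), $J\cdot\nabla\psi_k\to(1-4\Lambda\delta)e-C_*\delta m$ in distributions. Write $f=f(z,m)$. By (3.1),

$$\limsup_k\int\zeta\,G(\nabla\psi_k)\le\int\zeta\Big(\big[\Phi_0(f)+F_0(m)-mf\big]+m\big[L_0(b)-L(z,b)\big]+4\Lambda\delta e+C_*\delta m\Big).$$

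The first bracket equals $\int_{f_0(m)}^f(\phi_0(s)-m)\,ds$, which is at most $C\delta(1+m^\theta)m$. The second is at most $C\delta(1+|b|^2)$. So we can fix $\psi=\psi_k$ with $|\psi|\le C$ and $\int_{B_1}G(\nabla\psi)\le C\delta$.

**The comparison function.** Let $H_\varepsilon$ be the mollification of $H_0$ at scale $\varepsilon$. Let $\phi_\varepsilon(s)$ be the mollification of $\phi_0$ at scale $\varepsilon/4$, plus $\varepsilon^q(2+\tanh(s/\varepsilon))$. These satisfy the hypotheses of Section 2, with a larger universal $\Lambda$.

Let $\Phi_\varepsilon(s)=\int_0^s\phi_\varepsilon$. By (2.2), the integrand $\Phi_\varepsilon(\xi_0+H_\varepsilon(p))$ has positive definite Hessian. Let $v_\varepsilon$ be its minimizer from (T2), with boundary values $\psi$. Then $|v_\varepsilon|\le C$, and $|\nabla v_\varepsilon|\le N$ with $N$ independent of $\varepsilon$.

As $\varepsilon\to0$, the integrands and their gradients converge uniformly on $\{|\xi|\le N\}$, and likewise on any bounded set. Also

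$$\Big|\int_{B_1}J\cdot\nabla(v_\varepsilon-\psi)\Big|=\Big|\int_{B_1}S\,(v_\varepsilon-\psi)\Big|\le C\delta.$$

Minimality therefore gives $\int_{B_1}G(\nabla v_\varepsilon)\le C\delta$ for small $\varepsilon$. Define $\bar m$ and $\bar b$ from $\xi=\nabla v_\varepsilon$, and put $\bar J=\bar m(1,\bar b)$. For small $\varepsilon$, Proposition 2.1 gives

$$\bar m(1+|\bar b|^2)\le C,\qquad|\bar J(z)-\bar J(0)|\le C|z|^{\alpha_1}+\delta\qquad\text{in }B_{1/2}.\tag{4.3}$$

By (4.2), $\int_{B_{1/2}}|m-\bar m|\le C\delta^{2\gamma}$. For $\theta\ge1$ this follows from $|m-\bar m|^{1+\theta}\le CG$. For $\theta<1$ it follows from Cauchy–Schwarz, since $\int_{B_{1/2}}(m+\bar m)^{1-\theta}\le C$. Finally,

$$|mb-\bar m\bar b|\le m|b-\bar b|+|m-\bar m|^{1/2}\big(m|b|^2+\bar m|\bar b|^2\big)^{1/2},$$

as one checks separately for $m\ge\bar m$ and $m\le\bar m$. Hence $\int_{B_{1/2}}|J-\bar J|\le C\delta^\gamma$. Together with (4.3), this proves the lemma. ∎

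## 5. Oscillation of $u$ at points of the support

To apply Lemma 4.1 at small scales we must control the oscillation of $u$. A weak solution can jump in time inside the vacuum, so we work at points of $\operatorname{supp}m$. All oscillations are essential oscillations.

**Lemma 5.1.** *For each $\kappa\in(0,1)$ there are $\rho\in(0,1/8)$ and $\delta>0$ such that every $\delta$-solution with $0\in\operatorname{supp}m$ satisfies $\operatorname{osc}_{B_{4\rho}}u\le\rho^{1-\kappa}$.*

*Proof.* Let $(u_k,m_k)$ be $\delta_k$-solutions with $\delta_k\to0$ and $0\in\operatorname{supp}m_k$. We show that along a subsequence

$$\limsup_k\ \operatorname{osc}_{B_r}u_k\le Cr\log^2r\qquad(0<r\le r_0),\tag{5.1}$$

with $C$ and $r_0$ universal. The lemma then follows by contradiction, after fixing $\rho\le r_0/4$ with $4C\rho\log^2(4\rho)<\rho^{1-\kappa}$.

By Lemma 4.1, the functions $g_k=f_k(z,m_k)$ are bounded in $L^P(B_3)$. For a universal $C_0$, the functions $(g_k-C_0)_+$ tend to zero in measure on $B_{1/2}$, hence in $L^1(B_{1/2})$.

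Since $\partial_tu_k+|Du_k|\le g_k+C$ and $|u_k|\le1$, the $u_k$ are bounded in $BV(B_1)$. Along a subsequence, $u_k\to u$ in $L^P(B_1)$ and $H_k(z,p)\to H(p)$ locally uniformly. The conjugate $L$ of $H$ is $C^{1,1}$ and uniformly convex, with universal bounds. In the limit,

$$u_t+v\cdot Du\le L(v)+C_0\quad\text{in }B_{1/2},\quad\text{for every }v\in\mathbb R^d.\tag{5.2}$$

We may assume that all the solutions have the same type.

**Type (B).** Here $u_t=0$, so (5.2) gives $|Du|\le C$. By (T3), with growth exponent $2P$, the $u_k$ converge locally uniformly. This proves (5.1).

**Type (A).** Let $\overline u(z)$ and $\underline u(z)$ be the limits, as $r\to0$, of the essential supremum and infimum of $u$ on $B_r(z)$. Mollify (5.2), integrate along segments, and pass to the limit through Lebesgue points. For points of $B_{1/2}$ with $t'>t$, this gives

$$\overline u(t',x')\le\underline u(t,x)+(t'-t)\Big[L\Big(\frac{x'-x}{t'-t}\Big)+C_0\Big].\tag{5.3}$$

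By Lemma 3.2(i), for each $z\in B_{1/2}$ and $\ell>0$ there is a neighbourhood of $z$ on which

$$\underline u(z)-\ell\le u_k\le\overline u(z)+\ell\quad\text{a.e., for all large }k.\tag{5.4}$$

Since $0\in\operatorname{supp}m_k$, there is $a_k\in[-1,1]$ such that $(0,a_k)$ lies in the support of the image of $m_k\,dz$ under $z\mapsto(z,u_k(z))$. We may assume that $a_k\to a$.

*Claim.* There is a universal $s_0\le1/8$ such that for each $0<s\le s_0$ there are vectors $b_s^\pm$ with $|sb_s^\pm|\le1/4$ and

$$\overline u(s,sb_s^+)\ge a+sL(b_s^+),\qquad\underline u(-s,-sb_s^-)\le a-sL(b_s^-).\tag{5.5}$$

By the reflection (3.4), it suffices to find $b_s^+$. Suppose that none exists. Since $\overline u$ is upper semicontinuous, $\max_{|y|\le1/4}[\overline u(s,y)-sL(y/s)]<a$. For small $\varsigma\in(0,s)$, define

$$\Psi(t,x)=a-\sqrt\varsigma-\varsigma t+(t+\varsigma)L\Big(\frac x{t+\varsigma}\Big)\quad\text{on }Z=[-\varsigma/2,s]\times\overline{B'_{1/4}}.$$

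Then $\Psi_t+H(D\Psi)=-\varsigma$. For small $\varsigma$ we have $\Psi(0)<a$, and $\Psi>\overline u$ on the top of $Z$. On the lateral boundary, $\Psi\ge c/s-C>1$, provided $s_0$ is small.

Take $k$ large. Then $\Psi(0)<a_k$. By (5.4) and compactness, $u_k<\Psi$ a.e. near the top and the lateral boundary of $Z$. Also $\Psi_t+H_k(z,D\Psi)\le0$ on $Z$, so

$$J_k\cdot\nabla\Psi\le m_kL_k(z,b_k)\le e_k.$$

Choose $\chi$ with $\chi=0$ on $(-\infty,0]$ and $\chi'>0$ on $(0,\infty)$. Testing (3.2) on $Z$ with $(t+\varsigma/4)_+$ gives

$$0=\int_{Z\cap\{t>-\varsigma/4\}}\chi(u_k-\Psi)\,m_k+(t+\varsigma/4)\,\chi'(u_k-\Psi)\,(e_k-J_k\cdot\nabla\Psi).$$

Both terms are nonnegative. So $u_k\le\Psi$ holds $m_k$-a.e. near $0$. This contradicts $\Psi(0)<a_k$ and proves the claim.

We now compare incoming and outgoing velocities, as in the proof of Mather's graph theorem. Apply (5.3) between $(-s',-s'b_{s'}^-)$ and $(s,sb_s^+)$. By (5.5),

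$$sL(b_s^+)+s'L(b_{s'}^-)\le(s+s')\Big[L\Big(\frac{sb_s^++s'b_{s'}^-}{s+s'}\Big)+C_0\Big].$$

Uniform convexity gives $|b_s^+-b_{s'}^-|\le C$ whenever $1/2\le s/s'\le2$. Since $|b_s^\pm|\le C$ for $s\in[s_0/2,s_0]$, dyadic iteration gives $|b_s^\pm|\le C|\log s|$.

For $|z|\le s/2$, apply (5.3) between $z$ and each of the two points in (5.5). This yields

$$a-Cs\log^2s\le\underline u(z)\le\overline u(z)\le a+Cs\log^2s.$$

Now (5.4) and the compactness of $\overline B_{s/2}$ give (5.1). ∎

## 6. Proofs of Theorems 1, 3 and 4

From now on, multiplicative constants may depend on the data, on the compact subset considered, and on the solution. The Hölder exponents depend only on the quantities stated in the theorems.

**Proof of Theorem 1.** Let $z_0\in\operatorname{supp}m$ range over a compact subset of $\Omega$. For small $R$ and for $N\ge1$, put $\Theta(t,x)=(t_0+Rt/N,\ x_0+Rx)$, and

$$\tilde u=\frac{u\circ\Theta-\text{const}}{RN},\quad\tilde m=\frac{m\circ\Theta}{N^{2q}},\quad\tilde H(z,p)=\frac{H(\Theta z,Np)}{N^2},\quad\tilde f(z,m)=\frac{f(\Theta z,N^{2q}m)}{N^2}.$$

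This preserves (1.3), (H1) and (H2), and it replaces $M$ by $MR^\beta$. So $(\tilde u,\tilde m)$ is a $CR^\beta$-solution, provided that

$$\operatorname{osc}_{\Theta(B_4)}u\le RN.\tag{6.1}$$

Set

$$\mu=\frac{\beta\gamma}{n+\alpha_1},\qquad\kappa=\frac{\mu\alpha_1}{2(n+2q)},$$

where we may assume $\alpha_1\le1$. Take $\rho$ and $\delta$ from Lemma 5.1. Choose $R_0$ small, so that $CR_0^\beta\le\delta$ and $R_0^\mu\le1/2$. Since $u$ is locally bounded, (6.1) holds for $(R_0,N_0)$ with $N_0$ large, uniformly in $z_0$.

If (6.1) holds for $(R,N)$, then Lemma 5.1 gives $\operatorname{osc}_{\Theta(B_{4\rho})}u\le\rho^{1-\kappa}RN$. This implies (6.1) for $(\rho R,\rho^{-\kappa}N)$. By induction, (6.1) holds for

$$R_j=\rho^jR_0,\qquad N_j=\rho^{-\kappa j}N_0\le CR_j^{-\kappa}.$$

The set $\Theta(B_r)$ contains $B_{rR/N}(z_0)$ and has $N^d$ times its volume. The components of $J$ scale by at most $N^{2q+1}$. So Lemma 4.1 with $r=R_j^\mu$ gives

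$$\mathcal O\big(z_0,R_j^{1+\mu}/N_j\big)\le CN_j^{n+2q}\big(R_j^{\mu\alpha_1}+R_j^{\beta\gamma-n\mu}\big)\le CR_j^{\mu\alpha_1/2}.$$

The radii on the left form a geometric sequence, equal to a constant times $R_j^{1+\mu+\kappa}$. Hence $\mathcal O(z_0,r)\le Cr^\alpha$ for all small $r$, with $\alpha=\mu\alpha_1/6$.

An arbitrary small ball $B_r(z)$ either misses $\operatorname{supp}m$, in which case $J=0$ on it, or lies in $B_{2r}(z_0)$ for some $z_0\in\operatorname{supp}m$. Campanato's criterion now gives $J\in C^\alpha_{loc}$.

On $\{m>0\}$ the field $b$ is continuous, and hence so is $Du=D_vL(z,b)$. The functions of Lemma 3.1 satisfy

$$0\le m\big(f_k-\partial_tu_k-H(z,Du_k)\big)\le m\big(L(z,b)+f_k\big)-J\cdot\nabla u_k\to0\quad\text{in }L^1_{loc}.$$

So $u_t=f(z,m)-H(z,Du)$ on $\{m>0\}$, and $u$ is $C^1$ there. If the data are smooth, then $u$ is a $C^{1,\alpha}$ solution there of a smooth equation in divergence form. This equation is locally uniformly elliptic by (2.2), so Schauder theory gives smoothness. ∎

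**Proof of Theorem 3.** By (T3), with growth exponent $2P$, $u$ is locally Hölder continuous. So the Hamiltonian $H(x,p)+\lambda u(x)$ satisfies (H3) locally, with some exponent $\beta'>0$.

Regard $(u,m)$ as a time-independent solution for this Hamiltonian, with source $S=\lambda m-S_0$. Testing the equation with $u\zeta$ gives (4.1). Use the same rescaling as above. Taking $N_0$ large restores the bound on $\tilde H(z,0)$ in (H1).

The source becomes $RN^{-2q-1}S\circ\Theta$. So under (6.1) we obtain a $\delta$-solution of type (B), with $\delta=CR^{\min(\beta',\,1-d/\nu)}$. The previous proof shows that $J$ is locally Hölder continuous.

In particular $m$ is locally bounded, so $u$ is locally Lipschitz. Repeating the argument with $\beta'=\beta$ gives the stated dependence of $\alpha$. ∎

**Proof of Theorem 4.** By [2], $\sigma$ is continuous under these hypotheses. So locally $|Du|\le N$ for some $N\ge2$.

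Choose $g\in C^2[0,\infty)$ with $g''>0$, $g(1)=0$, and $g'(s)=s^q$ on $[1,N]$. Require also that $g'$ be linear near $0$ and affine for large $s$. Then $H(p)=g(|p|)$ satisfies (H1). With $\theta=1/q$, define

$$f(m)=g\Big(\frac1{1-m^\theta}\Big)\qquad\text{for }0\le m\le(1-1/N)^q.$$

On this interval $f'(m)$ is comparable to $m^{\theta-1}$, so $f$ has an extension satisfying (H2). For $m=(1-1/|Du|)_+^q$ we have

$$f(m)=H(Du)_+,\qquad\sigma=m\,DH(Du).$$

Theorem 3 shows that $\sigma$ is Hölder continuous, with an exponent depending on $d,q,\nu,N$.

It remains to remove the dependence on $N$. Near a point where $|\sigma|<1$, we may take $N=2$. Near a point where $|\sigma|\ge1$, $u$ is a $C^1$ solution of a smooth uniformly elliptic equation with right side in $L^\nu$. There $u\in W^{2,\nu}$, so $\sigma\in C^{1-d/\nu}$.

Finally, $(|Du|-1)_+Du/|Du|=|\sigma|^{\theta-1}\sigma$ is a locally Hölder function of $\sigma$. ∎

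## 7. Proof of Theorem 2

**Duality.** We use duality as in [4]. Let $\Phi(z,s)=\sup_{m\ge0}(ms-F(z,m))$. The integrand $\Phi(z,\xi_0+H(z,p))$ is finite, continuous, and convex in $\xi=(\xi_0,p)$. By [18], the conjugate of its integral on $C(\overline\Omega;\mathbb R^n)$ equals $\mathcal B$ on fields $m(1,b)\in L^1$ with $m\ge0$, and equals $+\infty$ on all other measures. The Fenchel–Rockafellar theorem and the minimality of $J$ give

$$\inf_{\psi\in C^1(\overline\Omega)}\int_\Omega\Phi\big(z,\psi_t+H(z,D\psi)\big)-J\cdot\nabla\psi=-\mathcal B(J).$$

Let $u_k$ be a minimizing sequence, and put $h_k=\partial_tu_k+H(z,Du_k)$. Then

$$\int_\Omega\big[\Phi(z,h_k^+)+F(z,m)-mh_k^+\big]+mh_k^-+m\big[H(z,Du_k)+L(z,b)-b\cdot Du_k\big]\to0.$$

All three terms are nonnegative. With $f=f(z,m)$, the first is at least $c(h_k^++f)^{q-1}|h_k^+-f|^2$. The third is at least $c\,m|Du_k-D_vL(z,b)|^2$. The whole integrand equals $\Phi(z,h_k^+)+F+mL-J\cdot\nabla u_k$. Hence

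$$h_k^+\to f\ \text{ in }L^P,\qquad\int m|Du_k-D_vL(z,b)|^2\to0,\qquad J\cdot\nabla u_k\to e\ \text{ in }L^1.\tag{7.1}$$

**An integral bound.** The function $t\mapsto\int u_km\,dx$ has derivative $\int J\cdot\nabla u_k\,dx$, which is bounded in $L^1(0,T)$. After adding constants to the $u_k$, we may assume that $|\int u_km\,dx|\le C$ for a.e. $t$.

Let $X,X'$ be independent random points of $[0,1)^d$ with densities $\varrho,\varrho'$. Put $\Xi=\max(\|\varrho\|_{1+\theta},\|\varrho'\|_{1+\theta})\ge1$. By Young's convolution inequality, each convex combination of $X$ and $X'$ has a density with $L^{1+\theta}$ norm at most $2^d\Xi$.

For $t<t'$, integrate $\frac d{ds}u_k\le h_k^++L$ along the segment from $(t,X)$ to $(t',X')$, and take expectations:

$$\int u_k(t')\varrho'-\int u_k(t)\varrho\le\frac C{t'-t}+C\,\Xi.$$

Fix $I\Subset(0,T)$. Choose a time $t$ before $\overline I$ at which $m(t)\in L^{1+\theta}$ and the normalization holds for all $k$. Take $\varrho=m(t)$ and let $\varrho'$ be arbitrary. By duality, $\|u_k(t')_+\|_{L^P}\le C$ for $t'\in I$. A time after $\overline I$ bounds the negative part in the same way. So $u_k$ is bounded in $L^P_{loc}(\Omega)$.

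**Passage to the limit.** The inequality $\partial_tu_k+c|Du_k|^2\le h_k^++C$ now bounds $u_k$ in $BV_{loc}$ and $Du_k$ in $L^2_{loc}$. Along a subsequence, $u_k\to u\in L^P_{loc}$ a.e. and in $L^1_{loc}$, and $Du_k\rightharpoonup Du$ in $L^2_{loc}$.

By convexity and (7.1), $u_t+H(z,Du)\le f(z,m)$. By (7.1) again, $b=D_pH(z,Du)$ a.e. on $\{m>0\}$. The chain rule for $u_k$ passes to the limit, and gives (3.2) with $\Psi=0$ as well as (3.3).

Since $u\in L^P_{loc}$, the integrals $\int_{I\times\mathbb T^d}(\pm u-a)_+^P$ tend to zero as $a\to\infty$. Lemma 3.2(ii) therefore gives $u\in L^\infty_{loc}(\Omega)$. Now (3.2) yields $\operatorname{Div}(uJ)=e$. So $(u,m)$ is a weak solution with flux $J$, and Theorem 1 applies. ∎
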